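\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3.2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{problem}[thm]{Problem}
\newtheorem{thmlet}{Theorem}
\renewcommand{\thethmlet}{\Alph{thmlet}}
\newtheorem{corlet}[thmlet]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
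\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\hl}[1]{\textbf{#1}}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cone}{cone}

\title{Liouville embeddings, Looijenga pairs, and\\ symplectic adjacency of singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the Liouville embedding problem for the Weinstein four-manifolds which are mirror to Looijenga pairs, assuming that the source has vanishing first Betti number. An embedding exists exactly when one mirror surface is isomorphic to a Zariski open subset of the other, or equivalently when the target is deformation equivalent to the source with Weinstein handles attached. In particular, the Milnor fiber of a singularity $T_{p,q,r}$ embeds symplectically into that of $T_{p',q',r'}$ if and only if the singularities are adjacent. The main step is to show that a homological epimorphism between the derived categories of the mirror surfaces forces an open embedding. We prove this by moving the periods of one surface until its spherical sheaves disappear, and then specializing back with the help of Mukai's symplectic form.
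\end{abstract}

\tableofcontents

\section{Introduction}

A basic way to compare two exact symplectic manifolds is to ask whether an arbitrarily small copy of one fits inside the other. Volume and capacities say nothing about this question, which can be stated as follows.

\begin{problem}[Liouville embedding problem]\label{prob:LEP}
For which Liouville domains $(M,\lambda)$ and $(M',\lambda')$ of the same dimension is there a Liouville embedding of $M$ into $M'$?
\end{problem}

\noindent By a \hl{Liouville embedding} we mean a smooth embedding $\iota$ of $M$ into the completion $\wh{M}'$ such that $\iota^*\lambda'-\lambda$ is exact. After scaling $\lambda$, one can use the Liouville flow to push the image into $M'$. The existence of such an embedding depends only on the deformation classes of the two domains. If $b_1(M)=0$, then every symplectic embedding $M\hookrightarrow \wh M'$ is a Liouville embedding.

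The classical obstructions come from Viterbo's transfer map in symplectic cohomology. Ganatra--Siegel \cite{GS} obtained finer ones from punctured rational curves, and used them to settle Problem~\ref{prob:LEP} for complements of normal crossing divisors in projective space, subject to inequalities on the total degrees. Related obstructions were developed by Moreno--Zhou \cite{MZ}. In another direction, Lazarev--Sylvan \cite{LS} studied Weinstein subdomains of cotangent bundles through localizations of the wrapped Fukaya category.

Singularity theory is a natural source of Liouville embeddings. If an isolated hypersurface singularity $g$ occurs in arbitrarily small deformations of $f$, in which case $f$ is said to be \hl{adjacent} to $g$, then the Milnor fiber of $g$ has a Liouville embedding into that of $f$ (see \cite[Lem.~9.9]{Kea14}). This suggests a special case of Problem~\ref{prob:LEP}:

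\begin{problem}[symplectic adjacency problem]\label{prob:SAP}
When does a Liouville embedding between Milnor fibers force an adjacency between the singularities?
\end{problem}

In this paper we answer Problem~\ref{prob:SAP} for the simple elliptic and cusp singularities in $\C^3$, and Problem~\ref{prob:LEP} for a much larger class of four-manifolds. For positive integers $p\leq q\leq r$ with $\frac1p+\frac1q+\frac1r\leq 1$, let $M_{p,q,r}$ be the Milnor fiber of
\[
T_{p,q,r}:\quad x^p+y^q+z^r+a\,xyz=0 ,
\]
where $a\neq 0$ is such that the singularity is isolated. This is a simply connected Weinstein domain, whose deformation class does not depend on $a$.

\begin{thmlet}\label{thm:milnor}
For two such triples, the following are equivalent:
\begin{enumerate}[label=(\alph*)]
\item there is a symplectic embedding $M_{p,q,r}\hookrightarrow \wh M_{p',q',r'}$;
\item $p\leq p'$, $q\leq q'$, and $r\leq r'$;
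\item the family $T_{p',q',r'}$ is adjacent to the family $T_{p,q,r}$.
\end{enumerate}
\end{thmlet}

\noindent For example, the affine cubic surface $M_{3,3,3}$ does not embed into $\wh M_{2,q,r}$, however large $q$ and $r$ are. Intersection forms do not detect this, since the Milnor lattice $E_6(-1)\oplus 0^{2}$ of $T_{3,3,3}$ is already a primitive sublattice of the Milnor lattice $E_8(-1)\oplus 0^{2}$ of $T_{2,3,6}$.

\medskip

To describe the larger class, call a finite list $\s=(v_1,\dots,v_n)$ of primitive vectors in $\Z^2$ a \hl{seed}. Repetitions are allowed. We say that $\s$ is \hl{spanning} if its vectors span $\R^2$. A seed determines a Weinstein domain and an algebraic surface:
\begin{itemize}
\item The domain $M_\s$ is obtained from the disk cotangent bundle of $\R^2/\Z^2$ by attaching Weinstein two-handles along the Legendrian circles
\[
\{(w,v_i/|v_i|) \;:\; \langle v_i,w\rangle=\alpha_i\},\qquad i=1,\dots,n,
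\]
where $\alpha_1,\dots,\alpha_n\in\R/\Z$ are distinct. It has Euler characteristic $n$, and $b_1(M_\s)=0$ exactly when $\s$ is spanning.
\item The surface $U_\s=Y_\s\smallsetminus D_\s$ is obtained from a smooth projective toric surface by blowing up, for each $i$ in turn, the point $-1$ of the boundary divisor with ray $v_i$, and then removing the strict transform $D_\s$ of the toric boundary.
\end{itemize}
Hacking--Keating \cite{HK} proved that $M_\s$ and $U_\s$ are homologically mirror. The domains $M_\s$ were studied by Shende--Treumann--Williams \cite{STW}. They include the Milnor fibers above and complements of anticanonical curves in del Pezzo surfaces (see \cite{HK,ACG,Var}).

The \hl{mutation} of $\s$ at $v_k$ replaces $v_k$ by $-v_k$, and replaces $v_i$ by
\[
v_i+\max\{0,\det(v_k,v_i)\}\,v_k\qquad\text{for } i\neq k.
\]
Two seeds are \hl{equivalent} if they are related by mutations, reordering, and the action of $\mathrm{GL}_2(\Z)$.

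\begin{thmlet}\label{thm:main}
Let $\s$ and $\s'$ be seeds, with $\s$ spanning. The following are equivalent:
\begin{enumerate}[label=(\alph*)]
\item there is a Liouville embedding of $M_\s$ into $M_{\s'}$;
\item up to Weinstein deformation, $M_{\s'}$ is obtained from $M_\s$ by attaching Weinstein handles;
\item $U_\s$ is isomorphic to a Zariski open subset of $U_{\s'}$;
\item $\s$ is a sublist of a seed equivalent to $\s'$.
\end{enumerate}
\end{thmlet}

One consequence is a classification of these manifolds, on which Liouville embeddings turn out to define a partial order.

\begin{corlet}\label{cor:torelli}
For spanning seeds $\s$ and $\s'$, the completions $\wh M_\s$ and $\wh M_{\s'}$ are symplectomorphic if and only if $\s$ and $\s'$ are equivalent. This holds as soon as each of $M_\s,M_{\s'}$ has a Liouville embedding into the other.
\end{corlet}

\begin{proof}
A symplectomorphism gives Liouville embeddings in both directions. By Theorem~\ref{thm:main}(d), such embeddings force the seeds to have the same length, and hence to be equivalent. The converse is the known mutation invariance of $M_\s$, recalled in Theorem~\ref{thm:HK}.
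\end{proof}

Condition (d) can also have arithmetic content. The next statement should be compared with the theorem of Evans--Smith \cite{ES} on Lagrangian pinwheels.

\begin{corlet}\label{cor:markov}
Let $k\geq 1$. There is a seed $(v,w)$ with $|\det(v,w)|=k$ such that $M_{(v,w)}$ has a Liouville embedding into the complement of a smooth plane cubic if and only if $k/3$ is a Markov number.
\end{corlet}

\begin{proof}
The complement of a smooth cubic has seed $((2,-1),(-1,2),(-1,-1))$ (see \cite{ACG}), whose three cyclic determinants all equal $3$. Suppose that $\det(v_1,v_2)=3a$, $\det(v_3,v_1)=3b$, and $\det(v_2,v_3)=3c$ are positive. Mutation at $v_1$ changes them to $-3a$, $-3b$, and $-3(3ab-c)$. Thus the triples $(a,b,c)$ which occur are exactly the Markov triples, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{rmk}
Theorem~\ref{thm:main} concerns existence. It does not say that a given embedding is isotopic to a standard one. The spanning hypothesis is used only to ensure that $M_\s$ has a unique grading, and we make no claim about sources whose vectors are all parallel.
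\end{rmk}

The obstruction behind these results is algebraic. A dg functor is a \hl{homological epimorphism} if restriction along it is fully faithful on derived categories of modules. Sylvan \cite{Syl} showed that the Viterbo functor of any Liouville embedding between Weinstein domains has this property. His theorem and homological mirror symmetry are the only inputs which we take from Floer theory. They reduce Theorems~\ref{thm:milnor} and \ref{thm:main} to the following result.

\begin{thmlet}\label{thm:alg}
Let $\s$ and $\s'$ be any seeds. If there is a $\C$-linear homological epimorphism $\Perf(U_{\s'})\to\Perf(U_\s)$, then there is an open embedding $U_\s\hookrightarrow U_{\s'}$.
\end{thmlet}

It is standard to look for such an embedding by following the skyscraper sheaves of $U_\s$ under the adjoint functor, as in \cite{BM}. The difficulty is that $U_{\s'}$ can behave like a K3 surface of large Picard rank. It may carry elliptic pencils and indefinite configurations of $(-2)$-curves, and then the image of a general skyscraper sheaf can be a complicated complex supported on a large curve. We do not classify these complexes. Instead we deform them to a nearby surface with no $(-2)$-curves, borrowing an idea which Huybrechts--Macr\`i--Stellari \cite{HMS} used for K3 surfaces. There they become sheaves, supported at points or on curves of genus one. This gives a map to the nearby surface, and Mukai's two-form \cite{Muk} prevents the map from collapsing when we return to $U_{\s'}$.

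\section*{Organization of the paper}
In \S\ref{sec:obs} we deduce Theorems~\ref{thm:milnor} and \ref{thm:main} from Theorem~\ref{thm:alg}, whose proof takes up the rest of the paper. In \S\ref{sec:deform} we extract a family of point objects from the functor and deform it. In \S\ref{sec:generic} we classify point objects on the generic fiber, and in \S\ref{sec:back} we specialize to obtain the open embedding.

\section{Obstructing Liouville embeddings via mirror surfaces}\label{sec:obs}

We first collect what we need about Looijenga pairs. We then state the two Floer-theoretic inputs and prove the symplectic results, taking Theorem~\ref{thm:alg} for granted.

\subsection{Open subsets of Looijenga interiors}

A \hl{Looijenga pair} $(Y,D)$ consists of a smooth projective rational surface and a connected nodal anticanonical curve with at least one node. Its \hl{interior} is $U=Y\smallsetminus D$. We write $\Omega$ for a two-form with divisor $-D$. A \hl{corner blowup} is the blowup of a node of $D$, with the reduced preimage of $D$ as the new boundary. An \hl{interior blowup} is the blowup of a smooth point of $D$, with the strict transform as the new boundary. A \hl{toric model} presents an iterated corner blowup of $(Y,D)$ as an iterated interior blowup of a toric pair. Its seed lists the rays of the boundary divisors containing the centers.

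The order of $\Omega$ along the exceptional curve over a point is $-1$, $0$, or $1$, according to whether the point is a node of $D$, a smooth point of $D$, or a point of $U$. It follows by induction that $\Omega$ has at most a simple pole along any divisor over $Y$, and that every such pole appears on an iterated corner blowup. Moreover, $\Omega$ vanishes along every divisor centered at a point of $U$.

\begin{lemma}\label{lem:open}
Let $(Y,D)$ and $(Y',D')$ be Looijenga pairs with interiors $U$ and $U'$. Let $\phi\colon U\dashrightarrow U'$ be a birational map, and suppose that the closure $\Gamma$ of its graph in $U\times Y'$ is contained in $U\times U'$. Then:
\begin{enumerate}[label=(\roman*)]
\item $\phi$ is an open embedding;
\item there are iterated corner blowups $\wt Y$ of $Y$ and $\wt Y'$ of $Y'$ such that $\phi^{-1}$ extends to a composition of interior blowups $\wt Y'\to\wt Y$.
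\end{enumerate}
\end{lemma}

\begin{proof}
The form $\phi^*\Omega'$ has no poles in $U$ and at most simple poles along $D$. Hence $\phi^*\Omega'=\Omega$ after scaling. If $\phi$ were undefined at $x\in U$, then $\Gamma$ would contain $\{x\}\times C$ for some curve $C\subset U'$. As a divisor over $Y$, the curve $C$ is centered at $x$, so $\Omega$ vanishes along it, whereas $\Omega'$ does not. Thus $\phi$ is a morphism. It is birational and \'etale, which gives (i).

Each component of $D$ is a pole of $\Omega'$, so all of them appear on some iterated corner blowup $\wt Y'$. The birational map $Y\dashrightarrow \wt Y'$ then contracts no curve, so its inverse is a composition of point blowups. Each center lies on the boundary, because $\Omega'$ has no zeros on $\wt Y'$. Corner blowups commute with interior blowups, and performing the former first gives (ii).
\end{proof}

\subsection{From embeddings to functors}

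We write $\cW(M)$ for the wrapped Fukaya category of a Weinstein domain $M$ with a grading, taken with complex coefficients and trivial background class. We always pass to its idempotent complete pretriangulated envelope.

\begin{thm}[{\cite[Thm.~1.1, Prop.~3.27, and \S6]{HK}}]\label{thm:HK}\hfill
\begin{enumerate}[label=(\roman*)]
\item For each seed $\s$, there is a grading of $M_\s$ for which $\cW(M_\s)\simeq\Perf(U_\s)$.
\item Any two toric models of a Looijenga pair have equivalent seeds.
\item Equivalent seeds give deformation equivalent Weinstein domains.
\end{enumerate}
\end{thm}

\noindent For (iii), see also \cite{STW}. In (i) it does not matter whether the equivalence is read at the triangulated or the dg level, by uniqueness of enhancements \cite{LO}.

\begin{thm}[\cite{Syl}]\label{thm:sylvan}
Let $M$ be a Liouville subdomain of $M'$, equipped with the restricted grading. Suppose that each of $M$ and $M'$ is Weinstein up to Liouville deformation. Then the Viterbo functor $\cW(M')\to\cW(M)$ is a homological epimorphism.
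\end{thm}

\noindent No assumption is made here on the cobordism between the two domains.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Adding vectors to a seed amounts to attaching handles, so (d) implies (b) by Theorem~\ref{thm:HK}(iii). It is clear that (b) implies (a).

Assume (a). After scaling $\lambda$ and changing $\lambda'$ by a compactly supported exact form, we may view $M_\s$ as a Liouville subdomain of $M_{\s'}$. The homotopy classes of gradings of $M_\s$ form a torsor over $H^1(M_\s;\Z)=0$. The restricted grading is therefore the one in Theorem~\ref{thm:HK}(i), and Theorem~\ref{thm:sylvan} gives a homological epimorphism $\Perf(U_{\s'})\to\Perf(U_\s)$. Now (c) follows from Theorem~\ref{thm:alg}.

Finally, assume (c). By Lemma~\ref{lem:open}(ii), an iterated corner blowup of $Y_{\s'}$ is obtained by interior blowups from an iterated corner blowup of $Y_\s$. Hence $(Y_{\s'},D_{\s'})$ has a toric model whose seed contains $\s$. This seed is equivalent to $\s'$ by Theorem~\ref{thm:HK}(ii), which gives (d).
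\end{proof}

\subsection{Milnor fibers}

Let $(Y_{p,q,r},D_{p,q,r})$ be the pair obtained from $\PP^2$ using the seed with $p$ copies of $(1,0)$, $q$ copies of $(0,1)$, and $r$ copies of $(-1,-1)$. Let $U_{p,q,r}$ be its interior. Keating \cite{Kea18} proved that
\begin{equation}\label{eq:keating}
\cW(M_{p,q,r})\simeq\Perf(U_{p,q,r}).
\end{equation}
The boundary $D_{p,q,r}$ is a triangle with self-intersection numbers $1-p$, $1-q$, $1-r$. By the Cauchy--Schwarz inequality, for positive $p,q,r$ such a triangle is negative semidefinite exactly when $\frac1p+\frac1q+\frac1r\leq 1$.

Negative semidefiniteness of the boundary is preserved by corner blowups and their inverses. In a negative semidefinite cycle with at least two components, every component has negative square, and no two $(-1)$-curves meet. Contractions of boundary $(-1)$-curves therefore commute, and they lead to a well-defined \hl{minimal cycle}. For $p\leq q\leq r$, the minimal cycle of $D_{p,q,r}$ has self-intersection numbers
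\begin{equation}\label{eq:cycles}
\begin{cases}
(1-p,\,1-q,\,1-r) & \text{if } p\geq 3,\\
(2-q,\,2-r) & \text{if } p=2,\ q\geq 4,\\
(6-r) & \text{if } p=2,\ q=3.
\end{cases}
\end{equation}
In particular, it determines the triple.

\begin{proof}[Proof of Theorem~\ref{thm:milnor}]
Adding $\epsilon(x^p+y^q+z^r)$ to the equation shows that (b) implies (c), and (c) implies (a) by \cite[Lem.~9.9]{Kea14}.

Assume (a). As in the previous proof, \eqref{eq:keating} and Theorems~\ref{thm:sylvan} and \ref{thm:alg} give an open embedding $U_{p,q,r}\hookrightarrow U_{p',q',r'}$. Take $\wt Y'\to\wt Y$ as in Lemma~\ref{lem:open}(ii).

Let $e$ be the last exceptional curve of $\wt Y'\to Y_{p',q',r'}$, if there is one. Its image in $\wt Y$ has square $-1+k$, where $k$ is the number of interior blowups on that component. The boundary of $\wt Y$ is negative semidefinite, so $k=0$. We can therefore contract $e$ and its image simultaneously. Repeating this, we arrive at a composition of interior blowups $Y_{p',q',r'}\to Y''$, where $Y''$ is obtained from $\wt Y$ by contracting boundary $(-1)$-curves.

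The boundary of $Y''$ is a negative semidefinite triangle with self-intersection numbers $1-p''$, $1-q''$, $1-r''$, where $p''\leq p'$, $q''\leq q'$, and $r''\leq r'$. It has the same minimal cycle as $D_{p,q,r}$. By \eqref{eq:cycles}, $(p'',q'',r'')$ is a permutation of $(p,q,r)$. Sorting the triples gives (b).
\end{proof}

\section{Deforming a family of point objects}\label{sec:deform}

We now start the proof of Theorem~\ref{thm:alg}. For the rest of the paper, put
\[
X:=U_\s,\qquad (Y,D):=(Y_{\s'},D_{\s'}),\qquad U:=Y\smallsetminus D,
\]
and fix a homological epimorphism $F\colon\Perf(U)\to\Perf(X)$. Let $\Lambda\subset\Pic(Y)$ be the lattice of classes orthogonal to all components of $D$, and let $H$ be an ample class on $Y$. Pullbacks and restrictions of complexes are always derived.

In this section we turn $F$ into a family of complexes on $Y$ parametrized by $X$. We then show that the family follows $Y$ along a suitable deformation.

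\subsection{The family attached to the functor}

\begin{lemma}\label{lem:family}
There is a perfect complex $\cE$ on $Y\times X$, with support disjoint from $D\times X$, whose restrictions $E_x$ to the closed points $x\in X$ have the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\Ext^*(E_x,E_{x'})\cong\Ext^*(\cO_x,\cO_{x'})$. This vanishes for $x\neq x'$, and for $x=x'$ it has dimensions $1,2,1$ in degrees $0,1,2$.
\item The Kodaira--Spencer map $T_xX\to\Ext^1(E_x,E_x)$ is an isomorphism.
\item The class $c:=c_1(E_x)$ lies in $\Lambda$ and satisfies $c^2=0$.
\item If $c\neq 0$, then $c\cdot H>0$, and $c\cdot N\geq 0$ for every $(-2)$-curve $N\subset U$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[\S3]{BNP}, an exact dg functor $\Perf(U)\to D^b\mathrm{Coh}(X)$ is the integral transform of a bounded coherent complex on $U\times X$ whose support is proper over $X$. Let $\mathcal K$ be this complex for $F$. It is perfect, since $U\times X$ is smooth. As $\omega_U$ is trivial, Grothendieck duality shows that the right adjoint $G$ of $F$, on quasicoherent complexes, has kernel $\mathcal K^\vee[2]$. Let $\cE$ be the extension of this kernel by zero to $Y\times X$, so that $E_x=G(\cO_x)$.

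By hypothesis $G$ is fully faithful, which gives (i). The Kodaira--Spencer map is the map which $G$ induces on $\Ext^1(\cO_x,\cO_x)=T_xX$ (see \cite[\S4]{Bri}), which gives (ii). The class $c$ is independent of $x$, and it lies in $\Lambda$ because $E_x$ vanishes near $D$. Since $E_x$ has rank zero, Riemann--Roch gives $-c^2=\chi(E_x,E_x)=0$.

For (iv), we are free to compose $F$ with autoequivalences of $\Perf(U)$. Suppose that $c\neq0$. The Hodge index theorem gives $c\cdot H\neq 0$, and after a shift we have $c\cdot H>0$. If $c\cdot N<0$ for a $(-2)$-curve $N\subset U$, then the spherical twist in $\cO_N$ replaces $c$ by its reflection $c+(c\cdot N)N$. This reflection preserves the closure of the positive cone, and it lowers the positive integer $c\cdot H$. So (iv) holds after finitely many twists.
\end{proof}

\noindent We fix such an $\cE$, and we put $d:=\chi(E_x)$, which is also independent of $x$.

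\subsection{Moving the periods}

Let $e_1,\dots,e_n\in\Pic(Y)$ be the total exceptional classes of the interior blowups which define $Y$. Together with the components of $D$ they generate $\Pic(Y)$, so the map
\[
\Lambda\to\Z^n,\qquad a\mapsto (a\cdot e_1,\dots,a\cdot e_n)
\]
is injective. Suppose that we move the $i$th center from $-1$ to $-u_i$, for each $i$. With coordinates chosen according to an orientation of the cycle $D$, the \hl{period} $\cO(a)|_D\in\Pic^0(D)\cong\mathbb G_m$ of a class $a\in\Lambda$ is then
\begin{equation}\label{eq:period}
\prod_{i=1}^n u_i^{\,a\cdot e_i}
\end{equation}
(see \cite[\S2]{GHK}). In particular, all periods of $(Y,D)$ itself are trivial.

Since $\C$ has infinite dimension over $\Q$, we can choose $\theta_1,\dots,\theta_n\in\C$ such that the homomorphism $a\mapsto\sum_i\theta_i(a\cdot e_i)$ on $\Lambda$ has kernel exactly $\Lambda\cap\Q c$. Put
\[
R:=\C[[t]],\qquad K:=\C((t)),\qquad u_i:=\exp(\theta_it)\in R^\times.
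\]
Performing the blowups over $R$, in order, gives a smooth projective family $\cY\to\Spec R$ with special fiber $Y$. It has a relative anticanonical divisor $\cD\cong D\times\Spec R$, and we put $\cU:=\cY\smallsetminus\cD$. Subscripts will denote base change. Restriction identifies $\Pic(\cY)$ with $\Pic(Y)$, and with $\Pic(\cY_L)$ for every field $L\supset K$. By \eqref{eq:period}, we have:
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} every class in $\Lambda\cap\Q c$ restricts to the trivial line bundle on $\cD$;
\item\label{P2} for every field $L\supset K$, each complete curve in $\cU_L$ has class in $\Q c$, and hence has square zero.
\end{enumerate}

\subsection{Lifting the family}

\begin{definition}
Let $L\supset K$ be a field. A \hl{point object} on $\cY_L$ is a perfect complex $E$ with support in $\cU_L$ such that $\Hom(E,E)=L$ and $\dim\Ext^1(E,E)\leq 2$. Its \hl{type} is the pair $(c_1(E),\chi(E))$.
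\end{definition}

Let $T=\Spec A\subset X$ be the open torus coming from the construction of $U_\s$. Put $\wh A:=A[[t]]$. This is a regular Noetherian domain, and all of its maximal ideals contain $t$.

\begin{prop}\label{prop:lift}
The complex $\cE_0:=\cE|_{Y\times T}$ extends to a perfect complex $\wh\cE$ on $\cY_{\wh A}$ with support in $\cU_{\wh A}$. For every field $L\supset K$ and every $R$-algebra map $\wh A\to L$, the restriction $\wh\cE_L$ is a point object of type $(c,d)$.
\end{prop}

\begin{proof}
Recall that the obstruction to lifting a perfect complex across a square-zero extension lies in an $\Ext^2$ group, and that its trace is the obstruction to lifting the determinant (see \cite{Lie,HT,STV}). Since $H^2(\cO_Y)=0$, the trace gives no information on $Y$ itself. We therefore pass to a double of $Y$.

Let $\cZ$ be the scheme obtained by gluing two copies of $\cY$ along $\cD$. It is finite and flat over $\cY$. On its special fiber $Z$ we have an exact sequence
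\[
0\to\cO_Y(-D)\to\cO_Z\to\cO_Y\to 0,
\]
whose outer terms live on the first and second copies respectively. Hence
\[
H^1(\cO_Z)=0\qquad\text{and}\qquad H^2(\cO_Z)=H^2(Y,\omega_Y)=\C.
\]
We regard complexes supported in $\cU$ as complexes on $\cZ$, supported on the first copy.

The trace $\Ext^2(E_x,E_x)\to H^2(\cO_Z)$ is Serre dual on $Y$ to the isomorphism $\C\to\Hom(E_x,E_x)$. The complex $\RHom(\cE_0,\cE_0)$ is perfect over $A$, and its fibers have cohomology only in degrees $0,1,2$. Its second cohomology thus commutes with base change, and by Nakayama's lemma the trace
\begin{equation}\label{eq:trace}
\Ext^2(\cE_0,\cE_0)\to H^2(\cO_{Z\times T})=A
\end{equation}
is an isomorphism.

By \ref{P1}, we can glue $\cO(c)$ on the first copy of $\cY$ to $\cO$ on the second, obtaining a line bundle $\cN$ on $\cZ$. A line bundle on $Z$ is determined by its restrictions to the two copies, because the units on $D$ are constant. Thus $\det E_x\cong\cN|_Z$ for all $x$. Since $\Pic(T)=0$, the seesaw principle shows that $\det\cE_0$ is the pullback of $\cN$.

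Suppose that $\cE_0$ has been lifted over $\wh A/(t^k)$. Since $H^1(\cO_{Z\times T})=0$, the determinant of this lift is again the pullback of $\cN$, and so it extends over $\wh A/(t^{k+1})$. The obstruction to extending the complex therefore lies in the kernel of \eqref{eq:trace}, which is zero. We obtain compatible lifts for all $k$. By Grothendieck's existence theorem for complexes (see \cite[\S3.6]{Lie} and \cite{Stacks}), they come from a perfect complex on $\cZ_{\wh A}$. The intersection of its support with the second copy is proper over $\wh A$ and misses $\{t=0\}$, so it is empty. This gives $\wh\cE$.

The type is constant in a connected family. Near a closed point of $\Spec\wh A$, Lemma~\ref{lem:family}(i) allows us to represent $\RHom(\wh\cE,\wh\cE)$ by a complex of free modules of ranks $1,2,1$ in degrees $0,1,2$, whose differentials vanish at that point. The identity of $\wh\cE$ gives a cocycle which generates the first module, so the first differential is zero. Every point of $\Spec\wh A$ specializes to a closed point, and hence $\wh\cE_L$ is a point object.
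\end{proof}

\section{Point objects on the generic fiber}\label{sec:generic}

The aim of this section is to parametrize the point objects of type $(c,d)$ by an open subset of $\cU$. It will be important that the parametrizing family is defined over $R$, although we only describe its members over extensions of $K$.

\subsection{Point objects are sheaves}

\begin{lemma}\label{lem:sheaf}
Every point object $E$ on $\cY_L$ is a shift of a sheaf with connected support. If $c_1(E)=0$, then $E$ is a shift of $\cO_y$ for some $y\in\cU(L)$.
\end{lemma}

\begin{proof}
Let $\mathcal H^i$ be the cohomology sheaves of $E$. By \ref{P2} we have $\chi(\mathcal H^i,\mathcal H^i)=-c_1(\mathcal H^i)^2=0$. The canonical bundle is trivial on $\cU_L$, so Serre duality gives
\[
\dim\Ext^1(\mathcal H^i,\mathcal H^i)=2\dim\Hom(\mathcal H^i,\mathcal H^i).
\]
As in \cite{BM}, we use the spectral sequence
\[
E_2^{j,k}=\bigoplus_i\Ext^j(\mathcal H^i,\mathcal H^{i+k})\Longrightarrow\Ext^{j+k}(E,E).
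\]
It is concentrated in $0\leq j\leq 2$, so $E_2^{1,0}$ survives. Each nonzero $\mathcal H^i$ thus contributes at least $2$ to $\dim\Ext^1(E,E)$, and there is exactly one of them. Its support is connected because it is simple.

If $c_1(E)=0$, this sheaf has finite length. The local ring acts on it through $\Hom(E,E)=L$, so it is the skyscraper sheaf of a rational point.
\end{proof}

\subsection{The genus one pencil}

In this subsection we assume that $c\neq0$. Write $c=mf$, with $m>0$ and $f\in\Pic(Y)$ primitive.

\begin{lemma}\label{lem:pencil}
There is a flat projective morphism $\pi\colon\cY\to\PP^1_R$ with fiber class $f$ which maps $\cD$ to the section at infinity. For every field $L\supset K$, its fibers over $\Aff^1_L$ are geometrically integral curves of arithmetic genus one, and they are the only complete integral curves in $\cU_L$.
\end{lemma}

\begin{proof}
We first show that $f$ is nef on $Y$. Let $L$ be the fraction field of $\wh A$. By Proposition~\ref{prop:lift} there is a complex on $\cY_L$ with support in $\cU_L$ and with $c_1=c\neq0$. Hence $\cU_L$ contains a complete integral curve. By \ref{P2} this curve has square zero and its class is a positive multiple of $f$. So $f$ is nef on $\cY_L$.

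Suppose that $N\subset Y$ is an integral curve with $f\cdot N<0$. Then $N^2<0$ by the Hodge index theorem, and $N\not\subset D$ since $f\in\Lambda$. By adjunction, $N$ is either a $(-2)$-curve in $U$ or a $(-1)$-curve. Lemma~\ref{lem:family}(iv) excludes the first case. In the second case, Riemann--Roch shows that the class of $N$ is also effective on $\cY_L$, which contradicts nefness there. Thus $f$ is nef on $Y$.

Let $\cF$ be the line bundle of class $f$ on $\cY$. On both $Y$ and $\cY_K$, property \ref{P1} gives an exact sequence
\[
0\to\cF(-D)\to\cF\to\cO_D\to0 .
\]
We have $H^2(\cF(-D))=H^0(\cF^{-1})^*=0$, so $H^1(\cF)$ surjects onto $H^1(\cO_D)\neq 0$, and $H^2(\cF)=0$. Since $\chi(\cF)=1$, we get $h^0(\cF)\geq 2$ on both fibers.

On $Y$, the moving part of $|f|$ has nonnegative square, and it is orthogonal to $f$ because $f$ is nef and $f^2=0$. It is therefore a positive multiple of $f$. As $f$ is primitive, there is no fixed part, and as $f^2=0$, there are no base points. Stein factorization and primitivity now show that $f$ is the fiber class of a map to $\PP^1$, and that $h^0(Y,\cF)=2$. By semicontinuity $h^0(\cY_K,\cF)=2$ as well, so the two sections extend over $R$. They define a morphism $\pi\colon\cY\to\PP^1_R$, which is flat because it is an equidimensional map between regular schemes.

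By \ref{P1}, $\pi$ maps $\cD$ to a section, which we take to be the section at infinity. The other fibers have arithmetic genus one by adjunction. The remaining claims follow from \ref{P2} and the primitivity of $f$.
\end{proof}

\subsection{A standard family}

To treat the two cases together, let $\pi$ be the identity map of $\cY$ when $c=0$. In both cases $\pi$ is flat and proper. Let $\cV\subset\cU$ be the union of the fibers of $\pi$ which do not meet $\cD$. Thus $\cV=\cU$ if $c=0$, and $\cV=\pi^{-1}(\Aff^1_R)$ otherwise.

\begin{prop}\label{prop:standard}
There is a perfect complex $\cP$ on $\cY\times_R\cV$, with support in $\cU\times_R\cV$, whose restrictions $P_y$ to the points $y\in\cV(L)$ satisfy the following for every field $L\supset K$.
\begin{enumerate}[label=(\roman*)]
\item Every point object of type $(c,d)$ on $\cY_L$ is a shift of some $P_y$.
\item $\Ext^*(P_y,P_{y'})=0$ for $y\neq y'$.
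\item The support of $P_y$ is the fiber of $\pi$ through $y$.
\end{enumerate}
\end{prop}

\begin{proof}
If $c=0$, take the structure sheaf of the diagonal and apply Lemma~\ref{lem:sheaf}.

Assume that $c\neq0$. The lattice $\Pic(Y)$ is unimodular, so there is a line bundle $\mathcal L$ on $\cY$ with $\mathcal L\cdot f=1$. Consider the functors
\[
\mathsf L(E):=E\otimes\mathcal L,\qquad \mathsf T(E):=\cone\big(\pi^*R\pi_*E\to E\big)
\]
on $\cV$. They preserve perfect complexes, and they commute with base change over $R$. Over a field $L\supset K$, both are autoequivalences of $\Perf(\cV_L)$, linear over $\Aff^1_L$. Indeed, $\mathsf T$ is a shift of the relative Fourier--Mukai transform whose kernel is the ideal of the diagonal. This transform is an equivalence for every projective fibration in Gorenstein curves of arithmetic genus one with trivial dualizing sheaf (see \cite{BK,HLS}; the assertion can be checked over an algebraic closure of $L$).

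A complex supported on a fiber of $\cV_L\to\Aff^1_L$ has $c_1=kf$ and $\chi=l$ for some integers $k,l$. The two functors act on these by
\[
\mathsf L\colon(k,l)\mapsto(k,k+l),\qquad \mathsf T\colon(k,l)\mapsto(k-l,l).
\]
These matrices generate $\mathrm{SL}_2(\Z)$. Their product has order six, so they even generate it as a monoid. We can thus find a composition $\Phi$ of copies of $\mathsf L$ and $\mathsf T$ which sends $(0,1)$ to the primitive vector in the direction of $(m,d)$.

Apply $\Phi$, in the first factor, to the structure sheaf of the diagonal of $\cV\times_R\cV$. The result is a perfect complex supported on $\cV\times_{\Aff^1_R}\cV$, which is proper over the second factor. Let $\cP$ be its extension by zero. Then $P_y=\Phi(\cO_y)$, which gives (ii). This complex is supported on an integral fiber and has $c_1\neq0$, which gives (iii).

Finally, let $E$ be a point object of type $(c,d)$. By Lemmas~\ref{lem:sheaf} and \ref{lem:pencil}, it is supported on a single fiber in $\cV_L$. Then $\Phi^{-1}(E)$ is a point object with $c_1=0$, and so it is a shift of some $\cO_y$ by Lemma~\ref{lem:sheaf}. This gives (i).
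\end{proof}

\section{Returning to the special fiber}\label{sec:back}

We now have two families of complexes, $\wh\cE$ and $\cP$, and the first is generically pulled back from the second. It remains to show that the classifying map reduces modulo $t$ to a birational map as in Lemma~\ref{lem:open}.

\subsection{The two-form of a family}

Let $B$ be an $R$-algebra, and let $\cG$ be a perfect complex on $\cY_B$ with support in $\cU_B$. Its Atiyah class in the direction of $B$ is a morphism
\[
a\colon\cG\to\cG\otimes_B\Omega^1_{B/R}[1].
\]
Fix an isomorphism $\omega_{\cY/R}\cong\cO(-\cD)$. Since $\cG(-\cD)\to\cG$ is an isomorphism, we can put
\[
\sigma_\cG:=\tr(a\wedge a)\in H^2\big(\cY_B,\;\omega_{\cY_B/B}\otimes_B\Omega^2_{B/R}\big)=\Omega^2_{B/R}.
\]
This is Mukai's two-form \cite{Muk}, written in terms of the Atiyah class as in \cite{KM}. We will use three standard properties, which follow from the naturality of the Atiyah class and of the trace.
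\begin{itemize}
\item The form depends only on the isomorphism class of $\cG$, and it changes sign under the shift $[1]$.
\item It commutes with pullback along maps of $R$-algebras. In particular, $\cP$ defines a regular relative two-form $\sigma_\cP$ on all of $\cV$, including the special fiber.
\item Its value on two tangent vectors at a point is, up to a nonzero universal constant, the Serre pairing of their Kodaira--Spencer classes.
\end{itemize}
By Lemma~\ref{lem:family}(ii) and Serre duality, the form $\sigma_\cE$ on $X$ is nondegenerate.

\subsection{Construction of the open embedding}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Let $L$ be the fraction field of $\wh A$. By Propositions~\ref{prop:lift} and \ref{prop:standard}, there is a point $\psi\in\cV(L)$ such that
\begin{equation}\label{eq:generic}
\wh\cE_L\cong P_\psi[j]\qquad\text{for some } j\in\Z.
\end{equation}
The localization $O$ of $\wh A$ at the prime $(t)$ is a discrete valuation ring with residue field $\C(X)$. Since $\cY$ is proper over $R$, the point $\psi$ extends to an element of $\cY(O)$. Its reduction is a rational map $\phi\colon X\dashrightarrow Y$. Let $\Gamma\subset X\times Y$ be the closure of the graph of $\phi$, and let $V\subset U$ be the special fiber of $\cV$.

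\medskip
\noindent\emph{Step 1: $\Gamma$ is contained in $X\times V$.}
By Proposition~\ref{prop:standard}(iii), the support of $\wh\cE_L$ is the fiber of $\pi$ through $\psi$. Since $\pi$ is flat, the closure of this fiber in $\cY_O$ is the entire fiber through $\psi\in\cY(O)$. The support of a perfect complex is closed and commutes with base change. Hence, over the generic point of $X$, the support of $\cE$ contains the fiber of $\pi$ through $\phi$.

The fibers of $\pi$ also form a flat family over the integral scheme $\Gamma$, so the same closure argument applies there. It shows that, for every $(x,y)\in\Gamma$, the fiber of $\pi$ through $y$ lies in the support of $E_x$. This fiber therefore misses $D$, which means that $y\in V$. In particular, $\psi\in\cV(O)$.

\medskip
\noindent\emph{Step 2: $\phi$ is dominant.}
Let $\partial_1,\partial_2$ be a basis of invariant vector fields on the torus $T$. Acting on coefficients, they define $R$-linear derivations of $\wh A$, and hence of $O$ and $L$. By \eqref{eq:generic} we have
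\[
\sigma_{\wh\cE}(\partial_1,\partial_2)=\pm\,(\psi^*\sigma_\cP)(\partial_1,\partial_2)
\]
in $L$. Both sides lie in $O$, because $\psi\in\cV(O)$ and $\sigma_\cP$ is regular on $\cV$. Reducing modulo $t$ gives
\[
\sigma_\cE=\pm\,\phi^*\big(\sigma_\cP|_V\big).
\]
The left side is nonzero, so $\phi$ is generically \'etale.

\medskip
\noindent\emph{Step 3: $\phi$ is birational.}
Extend $\psi$ to a morphism $S\to\cV$, where $S\subset\Spec\wh A$ is an open neighborhood of the prime $(t)$. Then $S\cap T$ is a dense open subset of $T$. Suppose that $x_1\neq x_2$ are closed points of $S\cap T$ at which $\phi$ is \'etale, and that $\phi(x_1)=\phi(x_2)=y$.

For $i=1,2$, the map $\psi$ induces an isomorphism between the completed local rings of $\cV$ at $y$ and of $S$ at $x_i$. Indeed, both are power series rings in two variables over $R$, and the map is an isomorphism modulo $t$. Choose a section $\eta\in\cV(R)$ through $y$. It lifts to sections $\xi_i\in S(R)$ through $x_i$ with $\psi\circ\xi_i=\eta$.

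By Propositions~\ref{prop:lift} and \ref{prop:standard}(i), the generic fiber of $\xi_i^*\wh\cE$ is a shift of $P_{y_i}$ for some $y_i\in\cV(K)$. The relative $\RHom$ from $\wh\cE$ to $\psi^*\cP$ is a perfect complex on $S$. It is nonzero at the generic point by \eqref{eq:generic}, and so it is nonzero at every point. Hence $\Ext^*(P_{y_i},P_{\eta_K})\neq0$, and Proposition~\ref{prop:standard}(ii) gives $y_1=y_2=\eta_K$.

It follows that the perfect complex of $R$-modules $\RHom(\xi_1^*\wh\cE,\xi_2^*\wh\cE)$ has nonzero generic fiber. Its special fiber $\RHom(E_{x_1},E_{x_2})$ must then be nonzero as well, contrary to Lemma~\ref{lem:family}(i). So $\phi$ is generically injective, and hence birational.

\medskip
We have shown that $\phi\colon X\dashrightarrow U$ is birational, and that the closure of its graph in $X\times Y$ lies in $X\times U$. By Lemma~\ref{lem:open}(i), $\phi$ is an open embedding.
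\end{proof}

\begin{rmk}
The functor $F$ need not be restriction along $\phi$. For instance, it could involve spherical twists, or a Fourier--Mukai transform along a genus one pencil. The proof avoids any description of the autoequivalences of $\Perf(U)$, and for this reason it needs no positivity assumption on the boundary $D$.
\end{rmk}

\begin{thebibliography}{ACG$^+$}

\bibitem[ACG$^+$]{ACG} B.~Acu, O.~Capovilla-Searle, A.~Gadbled, A.~Marinkovi\'c, E.~Murphy, L.~Starkston, and A.~Wu. \emph{Weinstein handlebodies for complements of smoothed toric divisors}. Mem. Amer. Math. Soc.

\bibitem[BNP17]{BNP} D.~Ben-Zvi, D.~Nadler, and A.~Preygel. \emph{Integral transforms for coherent sheaves}. J. Eur. Math. Soc. 19 (2017).

\bibitem[Bri99]{Bri} T.~Bridgeland. \emph{Equivalences of triangulated categories and Fourier--Mukai transforms}. Bull. London Math. Soc. 31 (1999).

\bibitem[BM01]{BM} T.~Bridgeland and A.~Maciocia. \emph{Complex surfaces with equivalent derived categories}. Math. Z. 236 (2001).

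\bibitem[BK06]{BK} I.~Burban and B.~Kreu{\ss}ler. \emph{On a relative Fourier--Mukai transform on genus one fibrations}. Manuscripta Math. 120 (2006).

\bibitem[ES18]{ES} J.~D.~Evans and I.~Smith. \emph{Markov numbers and Lagrangian cell complexes in the complex projective plane}. Geom. Topol. 22 (2018).

\bibitem[GS24]{GS} S.~Ganatra and K.~Siegel. \emph{On the embedding complexity of Liouville manifolds}. J. Differential Geom. 127 (2024).

\bibitem[GHK15]{GHK} M.~Gross, P.~Hacking, and S.~Keel. \emph{Moduli of surfaces with an anti-canonical cycle}. Compos. Math. 151 (2015).

\bibitem[HK22]{HK} P.~Hacking and A.~Keating. \emph{Homological mirror symmetry for log Calabi--Yau surfaces}. With an appendix by W.~Lutz. Geom. Topol. 26 (2022).

\bibitem[HLS09]{HLS} D.~Hern\'andez Ruip\'erez, A.~C.~L\'opez Mart\'in, and F.~Sancho de Salas. \emph{Relative integral functors for singular fibrations and singular partners}. J. Eur. Math. Soc. 11 (2009).

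\bibitem[HMS09]{HMS} D.~Huybrechts, E.~Macr\`i, and P.~Stellari. \emph{Derived equivalences of K3 surfaces and orientation}. Duke Math. J. 149 (2009).

\bibitem[HT10]{HT} D.~Huybrechts and R.~P.~Thomas. \emph{Deformation-obstruction theory for complexes via Atiyah and Kodaira--Spencer classes}. Math. Ann. 346 (2010).

\bibitem[Kea14]{Kea14} A.~Keating. \emph{Dehn twists and free subgroups of symplectic mapping class groups}. J. Topol. 7 (2014).

\bibitem[Kea18]{Kea18} A.~Keating. \emph{Homological mirror symmetry for hypersurface cusp singularities}. Selecta Math. 24 (2018).

\bibitem[KM09]{KM} A.~Kuznetsov and D.~Markushevich. \emph{Symplectic structures on moduli spaces of sheaves via the Atiyah class}. J. Geom. Phys. 59 (2009).

\bibitem[LS23]{LS} O.~Lazarev and Z.~Sylvan. \emph{Prime-localized Weinstein subdomains}. Geom. Topol. 27 (2023).

\bibitem[Lie06]{Lie} M.~Lieblich. \emph{Moduli of complexes on a proper morphism}. J. Algebraic Geom. 15 (2006).

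\bibitem[LO10]{LO} V.~Lunts and D.~Orlov. \emph{Uniqueness of enhancement for triangulated categories}. J. Amer. Math. Soc. 23 (2010).

\bibitem[MZ20]{MZ} A.~Moreno and Z.~Zhou. \emph{A landscape of contact manifolds via rational SFT}. arXiv:2012.04182.

\bibitem[Muk84]{Muk} S.~Mukai. \emph{Symplectic structure of the moduli space of sheaves on an abelian or K3 surface}. Invent. Math. 77 (1984).

\bibitem[STV15]{STV} T.~Sch\"urg, B.~To\"en, and G.~Vezzosi. \emph{Derived algebraic geometry, determinants of perfect complexes, and applications to obstruction theories for maps and complexes}. J. Reine Angew. Math. 702 (2015).

\bibitem[STW16]{STW} V.~Shende, D.~Treumann, and H.~Williams. \emph{On the combinatorics of exact Lagrangian surfaces}. arXiv:1603.07449.

\bibitem[Sta]{Stacks} \emph{The Stacks Project}. Chapter ``More on Flatness'', section ``Grothendieck's Existence Theorem, V''.

\bibitem[Syl19]{Syl} Z.~Sylvan. \emph{Orlov and Viterbo functors in partially wrapped Fukaya categories}. arXiv:1908.02317.

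\bibitem[Var26]{Var} U.~Varolgunes. \emph{Homological mirror symmetry for affine log Calabi--Yau surfaces}. arXiv:2608.13779.

\end{thebibliography}

\end{document}
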